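\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{property}[theorem]{Property}
\newcommand{\eps}{\varepsilon}
\newcommand{\mwm}{\mathsf{mwm}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\E}{\mathbb E}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\SM}{\textsc{Sparse-Match}}
\newcommand{\DM}{\textsc{Dec-Matching}}

\title{Decremental Matching in General Weighted Graphs\\ in Constant Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study how to maintain a $(1-\eps)$-approximate maximum weight matching in a general graph whose edges are deleted by an adaptive adversary. The best known algorithms are randomized and take total time $(m\eps^{-8}+n\eps^{-47})\plog\, n$ or $(m\eps^{-20}+n\eps^{-41})\plog\, n$. Even for unweighted bipartite graphs, the known update times grow with $n$.

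We remove the dependence on $n$. Our algorithm is always correct, and its expected amortized update time is $\eps^{-3}\plog(1/\eps)$. For unweighted graphs the time is $\eps^{-2}\plog(1/\eps)$, which also improves on the bipartite bounds. In addition, we give a deterministic algorithm for general weighted graphs with amortized update time $\eps^{-5}\log^2 n\cdot\plog(1/\eps)$.
\end{abstract}

\section{Introduction}

A dynamic algorithm keeps its solution up to date while an adversary modifies a graph. In the incremental model the adversary only inserts edges, and in the decremental model it only deletes them. This paper is about maintaining a $(1-\eps)$-approximate maximum weight matching in the decremental model.

For bipartite graphs, \cite{BGS20} obtained update time $\poly(\log n,1/\eps)$ by congestion balancing. The best bounds for unweighted bipartite graphs are now $\eps^{-3}\plog\, n$ and $\eps^{-2}n^{o(1)}$ \cite{JJST22,BKSW24}.

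Congestion balancing was extended to unweighted general graphs by \cite{ABD22}. Dudeja \cite{Dud23} extended it to weighted general graphs, with update time $2^{(1/\eps)^{O(1/\eps)}}\plog\, n\cdot\log R$, where $R$ is the ratio between the largest and smallest weights. A polynomial dependence on $1/\eps$ follows from \cite{CST25,BCD25}, which together give total time $(m\eps^{-20}+n\eps^{-41})\plog\, n$. Very recently, Chen \cite{Che26b} obtained $(m\eps^{-8}+n\eps^{-47})\plog\, n$.

In the incremental model, update times independent of $n$ are known \cite{GLS19,BK23}. To our knowledge, no such bound was known for deletions, even in unweighted bipartite graphs. Nor was a deterministic algorithm with polylogarithmic update time known for general graphs. We obtain both. As usual, we take $R$ and $1/\eps$ to be polynomial in $n$.

\begin{theorem}\label{thm:main}
Let $G$ be a graph with $m$ edges and weights in $[1,R]$, and let $\eps\in(0,1/2)$. There is a decremental algorithm that at all times explicitly maintains a $(1-\eps)$-approximate maximum weight matching, in expected total time
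\[O\big(m\cdot\min\{R,1/\eps\}\cdot\eps^{-2}\cdot\plog(1/\eps)\big).\]
The adversary may see the whole state of the algorithm, including all random bits used so far.
\end{theorem}

\begin{theorem}\label{thm:det}
The same problem can be solved deterministically in total time
\[O\big(m\cdot\min\{R,1/\eps\}\cdot\eps^{-4}\log^2 n\cdot\plog(1/\eps)\big).\]
\end{theorem}

For fixed $\eps$, the total time in Theorem~\ref{thm:main} is linear, which is optimal. For unweighted graphs it matches, up to $\plog(1/\eps)$ factors, what periodic recomputation \cite{GP13} achieves when all degrees are constant.

We do not settle the exponent of $1/\eps$. The lower bound of \cite{Dah16} for exact matching, which assumes the OMv conjecture, only rules out exponents below $1$. We also do not know whether the logarithms in Theorem~\ref{thm:det} are necessary.

\subsection{Our Techniques}

The earlier algorithms compute a fractional matching that is hard to damage, round it, and recompute it once an $\eps$ fraction of its weight is gone. This scheme needs $\Omega(\eps^{-2}\log^2(\eps^2n))$ recomputations \cite{CST25}. We work only with integral matchings and dual solutions. In this overview the graph is unweighted, has average degree $d$, and has a matching of size $\Omega(n)$.

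\paragraph{A primal-dual algorithm that survives deletions.}
We keep running the phases of Gabow--Tarjan \cite{GT91} and Duan--Pettie \cite{DP14} as edges disappear, with the very small dual step $\eps/d$. Deletions do not increase the dual objective, and this limits the number of phases to about $d/\eps^2$.

To make a phase cheap, we perturb the weights randomly, once. Then \emph{every} dual solution that the algorithm can produce has only about $n$ tight edges. Since this holds for all of them simultaneously, adaptivity does not help the adversary. The use of perturbation to break ties is in the spirit of \cite{MVV87}.

A deletion may also break a blossom. We liquidate large blossoms, an operation taken from scaling algorithms (see \cite{DPS18}), and repair small ones by an exact local search. The resulting update time is $\eps^{-2}\plog(d/\eps)$.

\paragraph{Removing the dependence on the density.}
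We run this algorithm on samples of average degree $\poly(1/\eps)$. When a sample has no large matching, its dual tells us which edges to sample more often. This idea is due to Clarkson \cite{Cla95}, and was used for matchings in \cite{AG18,Ass24,ABD22,Dud23}. With the usual exponential weights it costs a logarithmic number of passes over the graph.

We use polynomial weights instead, which remove a logarithm in bandit problems as well \cite{AB09}. They change so slowly that a typical edge is inspected only $O(\eps^{-2})$ times. For Theorem~\ref{thm:det}, we return to exponential weights and replace sampling by Euler splitting, as in the rounding algorithms of \cite{BKSW24,CST25}.

\paragraph{Notation.}
Graphs are simple, and the input has no isolated vertices. We write $G$ for the current graph and $\mwm(G)$ for the maximum weight of a matching in it. We use the word RAM. The notation $\Ot$ hides factors $\plog(R/\eps)$, and never hides $\log n$. We assume $\eps\le1/100$ and prove approximation ratios $1-O(\eps)$; the theorems follow by rescaling $\eps$. We may assume that all edges are eventually deleted.

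A \emph{dual} consists of nonnegative values $y(v)$ on vertices and $z(B)$ on odd vertex sets. We put
\[z(uv)=\sum_{B\ni u,v}z(B),\qquad yz(uv)=y(u)+y(v)+z(uv),\qquad \val=\sum_vy(v)+\sum_Bz(B)\tfrac{|B|-1}2 .\]
The dual \emph{covers} $e$ if $yz(e)\ge w(e)$. For every matching $M$,
\begin{equation}\label{eq:weak}
\sum_{e\in M}yz(e)+\sum_{v\text{ free}}y(v)\le\val .
\end{equation}

A \emph{blossom} $B$ is formed by an odd number, at least three, of disjoint children joined in a cycle of edges. Each child is a vertex or a blossom. The \emph{blossom edges} of $B$ are its cycle edges and those of its descendants. We call $B$ \emph{full} if $M$ contains $(|B|-1)/2$ of these edges; the remaining vertex is its \emph{base}.

A full blossom whose base is free can be \emph{rotated}, that is, rematched along its blossom edges, to have any chosen base. This takes $O(|B|)$ time and keeps its descendants full. Given a laminar family of full blossoms, the \emph{nodes} are the maximal blossoms and the vertices in no blossom. Alternating paths between nodes are lifted to the graph by rotations.

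\subsection*{Some Tools from the Literature}

\begin{lemma}[\cite{DP14}]\label{lem:dp}
A $(1-\eps)$-approximate maximum weight matching can be found deterministically in time $O(m\eps^{-1}\log\eps^{-1})$.
\end{lemma}

The next reduction is due to Chen \cite{Che26a}, and sharpens one from \cite{BCD25}.

\begin{lemma}[\cite{Che26a}]\label{lem:ratio}
Let $\mathcal A$ be a decremental algorithm for graphs with weight ratio $O(1/\eps)$. Suppose it explicitly maintains a $(1-\delta)$-approximate maximum weight matching, for a suitable $\delta=\eps/\plog(1/\eps)$, in total time $t$ per initial edge. Then for weight ratio $\poly(n)$, a $(1-\eps)$-approximation can be explicitly maintained under deletions in total time $O(m(t+\eps^{-3})\plog(1/\eps))$. The reduction is deterministic and only runs copies of $\mathcal A$ on subgraphs of $G$.
\end{lemma}

We also use the standard implementations of Edmonds' searches.

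\begin{lemma}[\cite{GT91,Gab17,Gab18}]\label{lem:search}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Given a matching, a maximal set of vertex-disjoint augmenting paths can be found in linear time. If no augmenting path exists, an alternating forest can be grown from the free vertices in linear time, shrinking blossoms into outer nodes, until every edge leaving an outer node ends at an inner node.
\item Suppose a weighted graph on $k$ vertices has a matching with exactly one free vertex and a family of full blossoms. Suppose a dual, with $z$ supported on these blossoms, covers all edges, with equality on matched edges and blossom edges. In $O(k^2)$ time, one weighted search from the free vertex produces another such configuration whose free vertex has $y=0$. The new dual is therefore optimal.

Each dual step of the search equals one of the following: the slack of an edge from an outer to an unlabelled node, half the slack of an edge between outer nodes, half the $z$-value of an inner blossom, or the $y$-value of an outer vertex.
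\end{enumerate}
\end{lemma}

Finally, three data structures are used. Each has linear (expected) preprocessing time and constant (expected) time per operation:
\begin{itemize}[nosep]
\item a static hash table of the edges \cite{FKS84};
\item deterministic lowest common ancestor queries \cite{HT84}, which let us evaluate $z(uv)$;
\item sampling in proportion to polynomially bounded integer weights that change over time \cite{HMM93}.
\end{itemize}

\subsection*{Main Result}

Both theorems follow from a bound that is linear in $R$.

\begin{lemma}\label{lem:bounded}
For weights in $[1,R]$, a $(1-\eps)$-approximate maximum weight matching can be maintained under deletions in expected total time $\Ot(Rm\eps^{-2})$, and deterministically in total time $\Ot(Rm\eps^{-4}\log^2n)$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:det}]
If $R\le1/\eps$, use Lemma~\ref{lem:bounded}. Otherwise use it as the algorithm $\mathcal A$ of Lemma~\ref{lem:ratio}. The randomized algorithm never errs, so only the expected times of its copies need to be added up.
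\end{proof}

We derive Lemma~\ref{lem:bounded} from an algorithm that has a fixed target weight. Let $\gamma=c\eps/\log(1/\eps)$ for a small absolute constant $c>0$.

\begin{theorem}\label{thm:period}
Let $G$ have $m\ge1$ edges with weights in $[1,R]$, and let $\nu\ge\mwm(G)$. There is an algorithm $\DM(G,\nu)$ that maintains a matching of weight at least $(1-11\eps)\nu$ until it terminates. Let $D$ be the number of deletions it processes. The algorithm has two versions.
\begin{enumerate}[label=(\alph*)]
\item The randomized version takes expected time $\Ot(Rm\eps^{-1}+R\,\E[D]\eps^{-2})$. With probability at least $1/2$, at termination $\mwm(G)\le(1-2\eps)\nu$ or $D\ge\gamma m/2$.
\item The deterministic version requires the weights to be powers of $1+\eps$. It takes time $\Ot((Rm\eps^{-3}+RD\eps^{-4})\log^2n)$, and at termination $\mwm(G)\le(1-2\eps)\nu$.
\end{enumerate}
\end{theorem}

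\paragraph{Description of Algorithm for Lemma~\ref{lem:bounded}.}
For the deterministic version, first round the weights down to powers of $1+\eps$. Sort the vertices as $v_1,\dots,v_n$ by nonincreasing initial degree. Let $G_r$ be the current graph without $v_1,\dots,v_r$. Start with $r$ equal to the least power of two that is at least $n$, and repeat the following until $G$ is empty.
\begin{enumerate}
\item Use Lemma~\ref{lem:dp} to find $\nu$ with $\mwm(G_r)\le\nu\le\mwm(G_r)/(1-\eps)$.
\item If $rR>\eps\nu$, replace $r$ by $\lfloor r/2\rfloor$. Otherwise run $\DM(G_r,\nu)$ until it terminates.
\end{enumerate}
We call a run of \DM{} a \emph{period}. Its \emph{size} is the number of edges of $G_r$ when it starts.

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
During a period, $\mwm(G)\le\nu+rR\le(1+\eps)\nu$. Hence the matching is $(1-12\eps)$-approximate.

When a value $r\ge1$ is reached by halving, the failed test gives $\mwm(G)\le4rR/\eps$. From then on $G_r$ has a vertex cover of size at most $8rR/\eps$, so it has at most
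\[m_r=\sum_{r<i\le 9rR/\eps}\deg(v_i)\]
edges, where the degrees are the initial ones. When $r=0$ is reached we have $\mwm(G)\le2R/\eps$, and we put $m_0=m$. Each index $i$ occurs in $O(\log(R/\eps))$ of these sums, so $\sum_rm_r=\Ot(m)$.

Consider the periods that end with $\mwm(G_r)\le(1-2\eps)\nu$. Each of them shrinks $\mwm(G_r)$ by a factor $1-\eps$. Every period starts with $\mwm(G_r)\ge\max\{1,(1-\eps)rR/\eps\}$. So there are $\Ot(1/\eps)$ such periods for each $r$, and their total size is $\Ot(m/\eps)$.

The periods in which at least a $\gamma/2$ fraction of the edges is deleted have total size at most $2m/\gamma=\Ot(m/\eps)$. The size of a period is fixed before it starts, and with conditional probability at least $1/2$ the period is of one of these two kinds. Hence the expected total size of all periods is $\Ot(m/\eps)$. In the deterministic version all periods are of the first kind.

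Now sum the bounds of Theorem~\ref{thm:period}. Step 1 costs $\Ot(m/\eps^2)$ in total. Building the graphs $G_r$ scans each adjacency list once.
\end{proof}

\section{Algorithm for Theorem~\ref{thm:period}}

Both versions of \DM{} use the following subroutine, which is fast on sparse graphs. We construct it in Sections~\ref{sec:blocks} and~\ref{sec:sparse}. The number $\tau=\Theta(\eps^{-1}\log^2(2R))$ is fixed there.

\begin{lemma}\label{lem:sparse}
Let $H$ have at most $h\ge1$ edges, with weights in $[1,R]$. Let $\nu\ge\max\{1,\mwm(H)\}$ and $d=\lceil h/\nu\rceil$. The algorithm $\SM(H,h,\nu)$ maintains a matching of weight at least $(1-11\eps)\nu$ under deletions. When it terminates, it returns a dual with the following properties.
\begin{enumerate}[label=(\alph*)]
\item It covers all remaining edges of $H$, and $\val\le(1-8\eps)\nu$.
\item The support of $z$ is laminar, and its sets have at most $\tau$ vertices each. The supports of $y$ and $z$ involve $O(\nu)$ vertices, and $yz\le8R$ on all pairs.
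\item The function $yz$, on all pairs of vertices, can be recovered by a fixed rule from at most $9\nu$ labelled edges of the initial $H$. The labels come from a fixed set of size $\poly(dR/\eps)$.
\end{enumerate}
For $D$ deletions, the expected time is $(Rh\eps^{-1}+R\,\E[D]\eps^{-2})\plog(dR/\eps)$. A deterministic version takes time $\Ot(Rh\eps^{-1}+RD\eps^{-2}(d+\log n))$.
\end{lemma}

\subsection{The Randomized Version}

Let $K=C(R/\eps)^2$ for a large constant $C$, and let $P=\lceil K\nu\rceil$. If $m\le KP$, we run $\SM(G,m,\nu)$. Here $d=\poly(R/\eps)$, so Theorem~\ref{thm:period}(a) follows. From now on $m>KP$, and we put $N=\lceil m/P\rceil\ge K$.

\paragraph{Description of \DM.}
Each edge has a \emph{surplus} $S_e$, initially $\eps N$. The algorithm also stores an estimate $\widetilde S_e$ with $\widetilde S_e/2\le S_e\le3\widetilde S_e/2$. An edge is \emph{critical} if $\widetilde S_e\le64R$. The algorithm terminates after $N$ iterations of the following steps, or earlier if $G$ becomes empty.
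\begin{enumerate}
\item If there are more than $P$ critical edges, \emph{abort}, that is, terminate early.
\item Draw $P$ edges of $G$ independently, with probabilities proportional to $\widetilde S_e^{-3}$ up to a factor of two. Let $H$ consist of these edges and the critical edges.
\item Run $\SM(H,2P,\nu)$ and output its matching. Stop it as soon as $\gamma P$ edges of $H$ have been deleted.
\item If it returned a dual before that, call this a \emph{dual iteration} and put $c(e)=yz(e)/w(e)$ for all $e\in G$. Otherwise put $c(e)=1$. Add $c(e)-1+\eps$ to every $S_e$.
\end{enumerate}

A surplus changes by at most $8R$ per iteration. Moreover, $S_e\ge16R$ always holds for the remaining edges. Indeed, a critical edge lies in $H$, so its surplus grows. Any other edge has $S_e\ge32R$ and loses at most $1$.

Step 4 is done implicitly. We keep the running sum of $y(v)$ for every vertex and of $z(e)$ for every edge. By Lemma~\ref{lem:sparse}(b) and the hash table, updating these sums takes $O(\nu\tau)=O(P)$ time. From them, any $S_e$ can be computed in constant time.

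To \emph{inspect} an edge, we set $\widetilde S_e=S_e$, update its sampling weight and critical status, and schedule its next inspection $\lfloor S_e/16R\rfloor$ iterations later. This keeps the estimates valid.

We analyze the potential $\Psi=\sum_{e\in G}S_e^{-2}$. Fix the history up to an iteration that does not abort. Put $q(e)=S_e^{-3}$ and $Q=\sum_eq(e)$. Let $X$ be the set of edges that survive the iteration and have $c(e)<1$. The next claim is a sample compression argument \cite{LW86} in which the deleted edges are counted as part of the compressed sample.

\begin{claim}\label{cl:violate}
$\E[q(X)]\le\eps Q/4$.
\end{claim}
\begin{proof}
The set $X$ is empty unless this is a dual iteration. In that case let $X'$ consist of the edges that were present at the start of the iteration, are not covered by the dual, and are not deleted edges of $H$. Then $X\subseteq X'$ and $X'\cap H=\emptyset$.

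View $H$ as a list of at most $2P$ entries. The set $X'$ is determined by the at most $9\nu$ labelled entries of Lemma~\ref{lem:sparse}(c), together with at most $\gamma P$ deleted entries. The number of choices of positions and labels is
\[\exp\big(O(\nu\log K+\gamma P\log(1/\gamma))\big).\]
Fix one choice, and condition on the entries at those positions. This fixes $X'$, and at least $P/2$ draws remain independent of it. Each draw picks $e$ with probability $\Omega(q(e)/Q)$. So if $q(X')\ge\eps Q/8$, all of them miss $X'$ with probability at most $\exp(-\Omega(\eps P))$.

For $c$ small and $C$ large, a union bound gives $\Pr[q(X)\ge\eps Q/8]\le\exp(-\Omega(\eps P))\le\eps/8$. The claim follows since $q(X)\le Q$.
\end{proof}

\begin{claim}\label{cl:super}
$\Psi$ is a nonnegative supermartingale.
\end{claim}
\begin{proof}
For $S\ge16$ we have $(S+\eps)^{-2}\le S^{-2}-\eps S^{-3}$ and $(S-1)^{-2}\le S^{-2}+3S^{-3}$. So the term of an edge in $X$ grows by at most $3q(e)$. The term of any other edge, deleted or not, drops by at least $\eps q(e)$. Hence $\Psi$ changes by at most $-\eps Q+4q(X)$, and Claim~\ref{cl:violate} applies.
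\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}(a)]
Initially $\Psi=\Psi_0=m/(\eps N)^2\le P/(\eps^2K)$. By Claim~\ref{cl:super} and the maximal inequality, $\Psi$ stays below $2\Psi_0$ with probability at least $1/2$. A critical edge has $S_e\le96R$. So in this event there are never more than $2(96R)^2\Psi_0\le P$ critical edges, and the algorithm does not abort.

Suppose all $N$ iterations are completed. If at least half of them are not dual iterations, then $D\ge\gamma PN/2\ge\gamma m/2$. Otherwise, every remaining edge satisfies
\[0\le S_e=2\eps N+\sum_{\text{dual iterations}}(c(e)-1).\]
So the average of the returned duals has $yz(e)\ge(1-4\eps)w(e)$ on all remaining edges. By \eqref{eq:weak},
\[\mwm(G)\le\frac{1-8\eps}{1-4\eps}\,\nu\le(1-2\eps)\nu.\]

It remains to bound the time. In the calls to \SM{} we have $d=O(K)$, so together they take expected time $\Ot(NRP\eps^{-1}+R\,\E[D]\eps^{-2})$, and $NP\le2m$.

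Apart from one inspection per edge, the inspections can be paid for by charging $O(R/S_e)$ to each edge in each iteration. By Cauchy--Schwarz and Claim~\ref{cl:super},
\[\E\Big[\sum_e1/S_e\Big]\le\E\big[\sqrt{m\Psi}\big]\le\sqrt{m\Psi_0}=\frac m{\eps N}.\]
Over $N$ iterations, the inspections therefore cost $O(Rm/\eps)$ in expectation.
\end{proof}

\subsection{The Deterministic Version}

Now let $P=\lceil C\tau\nu/\eps\rceil$ for a large constant $C$, and use the deterministic version of \SM. If $m\le P$, we run it on $G$. Since $d=\Ot(\eps^{-2})$, this suffices. Otherwise let $J$ be the power of two with $m/\eps\le JP<2m/\eps$.

\begin{claim}\label{cl:split}
Take $k_e$ copies of each edge $e$, at most $JP$ in total. In time $O(JP\log n)$ the copies can be divided into $J$ parts, so that in every part each of the following is within $O(1)$ of a $1/J$ fraction of its total: the number of copies, the multiplicity of any edge, and the degree of any vertex among the edges of any one weight.
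\end{claim}
\begin{proof}
Halve recursively. Give $\lfloor k_e/2\rfloor$ copies of $e$ to each half. For each weight, decompose the leftover edges into Euler trails and assign the edges of each trail to the two halves alternately. Choose the first assignment on each trail so as to balance the sizes. One halving makes an additive error of $O(1)$ in each quantity, and each later halving halves this error.
\end{proof}

\paragraph{Description of \DM.}
Each edge has a multiplier $q(e)$, initially $1$. Let $Q$ be the sum of the multipliers of the remaining edges, and let $\eta=\eps/9$. While $Q\ge1$, the algorithm runs an \emph{epoch}:
\begin{enumerate}
\item Split $k_e=\lfloor JPq(e)/Q\rfloor$ copies of each edge $e$ into $J$ parts by Claim~\ref{cl:split}.
\item Take the parts in turn. Run \SM{} on the surviving edges of the current part until it returns a dual. If the part has by then lost more than $2\eps P$ copies, \emph{abandon} it and take the next one. If no part is left, end the epoch.
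\item At the first part that is not abandoned, define for each edge $e=uv$
\[c(e)=\frac{\min\{y(u),w(e)\}+\min\{y(v),w(e)\}+\min\{z(e),w(e)\}}{w(e)}\in[0,3].\]
Multiply $q(e)$ by $1-\eta(c(e)-1+5\eps)$, and end the epoch.
\end{enumerate}
Floating point numbers with $O(\log n)$ bits are accurate enough for the multipliers.

\begin{proof}[Proof of Theorem~\ref{thm:period}(b)]
Consider Step 3. Below, $q$ and $Q$ are the values at the start of the epoch, and sums are over the edges present then. Since $\sum_e k_e\ge(1-\eps)JP$, the part has at least $(1-3\eps)P-O(1)$ surviving copies. Each of them has $c(e)\ge1$.

By Claim~\ref{cl:split}, the sum of $c$ over the part exceeds $J^{-1}\sum_ek_ec(e)$ by at most
\[O\Big(\sum_vy(v)\sum_{i\ge0}(1+\eps)^{-i}+\sum_ez(e)\Big)=O(\nu/\eps+\tau\nu).\]
Here we used $\sum_ez(e)\le\sum_Bz(B)\binom{|B|}2\le\tau\cdot\val$. For large $C$ we get $J^{-1}\sum_ek_ec(e)\ge(1-4\eps)P$, and therefore $\sum_eq(e)c(e)\ge(1-4\eps)Q$.

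Let $\delta Q$ be the total multiplier of the edges deleted during the epoch. An epoch that reaches Step 3 multiplies $Q$ by at most $1-\eta\eps-\delta/2$. Any other epoch multiplies it by $1-\delta$, and has $\delta>2\eps$. So there are $O(\eps^{-2}\log n)$ epochs, and their values of $\delta$ sum to $O(\log n)$.

An epoch abandons at most $\delta J/2\eps$ parts. Hence there are $O((\eps^{-2}+J/\eps)\log n)$ calls to \SM, each with $h=O(P)$ and $d=\Ot(\eps^{-2})$. They take time $\Ot((Rm\eps^{-3}+RD\eps^{-4})\log n)$ in total. The splitting takes $O(m\eps^{-3}\log^2n)$ in total.

At termination every remaining edge has $q(e)<1$. For $a\in[-1,3]$ we have $\ln(1-\eta a)\ge-\eta(a+\eps)$. So the average of $c(e)$ over the executions of Step 3 exceeds $1-6\eps$. Since $c(e)\le yz(e)/w(e)$, averaging the duals gives $\mwm(G)\le(1-8\eps)\nu/(1-6\eps)\le(1-2\eps)\nu$.
\end{proof}

\section{Building Blocks for \SM}\label{sec:blocks}

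We fix the parameters
\[L=\lceil\log_2R\rceil+2,\qquad T=\lceil32L/\eps\rceil,\qquad\tau=5TL,\qquad U=dT,\qquad W=2^{L-1}U.\]
Note that $2RU\le W\le4RU$. The algorithm works with the even integer weights
\[\hat w(e)=2\lceil Uw(e)/2\rceil+2+2\xi_e,\]
where the $\xi_e$ are independent and uniform in $\{0,\dots,\lfloor\eps U/4\rfloor\}$. The deterministic version takes $U=T$ and $\xi_e=0$. In both versions,
\begin{equation}\label{eq:scale}
Uw(e)+2\le\hat w(e)\le(1+\eps)Uw(e).
\end{equation}
Every matching has at most $\nu$ edges, and $\hat w$-weight at most $(1+\eps)U\nu\le2U\nu$. Nothing in this section depends on the values $\xi_e$.

\begin{property}\label{prop:inv}
The algorithm maintains a matching $M$, a laminar family $\Omega$ of full blossoms that is closed under taking descendants, and a dual with $z$ supported on $\Omega$, such that:
\begin{enumerate}[label=(\alph*)]
\item \textbf{Granularity.} All $y(v)$ are integers, all $z(B)$ are even, and $yz(e)$ is even on blossom edges.
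\item \textbf{Domination.} $yz(e)\ge\hat w(e)-2$ for all edges of $H$.
\item \textbf{Tightness.} $yz(e)\le\hat w(e)$ for matched edges and blossom edges.
\item \textbf{Positivity.} Every maximal blossom has $z>0$.
\end{enumerate}
\end{property}

Each operation below ends by repeatedly discarding maximal blossoms with $z=0$. This restores (d) and does not affect the rest.

We also always have $y(v)+\sum_{B\ni v}z(B)\le W$. For a vertex that is matched or lies in a blossom, this follows from tightness. For the other vertices it holds initially, and no operation will increase this sum. Since all blossoms are full, \eqref{eq:weak} holds with equality for $M$.

\begin{definition}
The \emph{levels} are the $L$ numbers $0,U,2U,4U,\dots,W/2$. For a level $\theta$, let $\bar\theta=\max\{\theta,U\}$, and let $n_\theta$ be the number of free vertices with $y>\theta$. A blossom is \emph{large} if it has more than $\tau$ vertices. Let $\lambda$ be the number of inclusion-minimal large blossoms. We define
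\[\Sigma=\sum_\theta\bar\theta n_\theta,\qquad F=\sum_\theta n_\theta,\qquad\Pi=4TL\lambda+\frac12\sum_{B\text{ large}}z(B),\]
\[\Phi=\val+2TF+\Pi-(1-10\eps)U\nu .\]
\end{definition}

The values $y$ on free vertices sum to at most $\Sigma$. With tightness this gives
\begin{equation}\label{eq:gap}
\val\le\hat w(M)+\Sigma .
\end{equation}
A large blossom contains at least $\tau/2$ matched edges, so
\begin{equation}\label{eq:large}
\lambda\le2\nu/\tau\qquad\text{and}\qquad\frac12\sum_{B\text{ large}}z(B)\le\val/\tau .
\end{equation}

\subsection{Phases and Rounds}

A phase takes a level $\theta$ and a set $A$ of free \emph{active} vertices, whose values $y$ all have the same parity. It differs from a phase of \cite{DP14} in that it never lowers a value $y$ below $\theta$ and does not search through light edges. This is what makes the final bound linear in $R$.

\begin{definition}
An edge is \emph{light} if $\hat w(e)\le\theta$, and \emph{heavy} otherwise. An edge is \emph{eligible} if it is heavy, joins two different nodes, and is either unmatched with $yz(e)=\hat w(e)-2$ or matched with $yz(e)=\hat w(e)$.

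A \emph{root} is a node containing an active vertex. A \emph{terminal} is any other node that is free, or is matched to another node by a light edge. A vertex is \emph{low} if $y\le\theta$.
\end{definition}

\paragraph{Description of \textsc{Phase}$(\theta,A)$.}
Let $\Gamma$ denote the graph of eligible edges, restricted to the roots and the nodes matched by eligible edges.
\begin{enumerate}
\item Augment along a maximal set of disjoint augmenting paths of $\Gamma$. Remove their ends from $A$.
\item Grow an alternating forest in the updated $\Gamma$ from the remaining roots. Add the blossoms it shrinks to $\Omega$, with $z=0$.
\item Direct the eligible unmatched edges from outer nodes to inner nodes and terminals. Direct the matched forest edges from inner to outer nodes. A \emph{target} is a terminal, or an outer node containing a low vertex. By depth-first search, find a maximal set of node-disjoint directed paths from roots to targets, allowing paths of length zero. For each path, remove its active vertex from $A$, and then:
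\begin{itemize}[nosep]
\item if it ends at a terminal, unmatch the light edge of that terminal, if any, and augment;
\item otherwise flip the path, which frees the target, and rotate the target to have a low base.
\end{itemize}
\item Let $\Out$ and $\In$ be the smallest sets of nodes such that $\Out$ contains the remaining roots, eligible unmatched edges lead from $\Out$ into $\In$, and eligible matched edges lead from $\In$ into $\Out$. On each node of $\Out$, decrease all $y$ by $1$, and increase $z$ by $2$ if the node is a blossom. On each node of $\In$, do the opposite.
\end{enumerate}

\begin{claim}\label{cl:sets}
In Step 4, the sets $\Out$ and $\In$ are disjoint. No node of $\Out$ contains a low vertex. No node of $\In$ is a root, a terminal, or a blossom created in this phase.
\end{claim}
\begin{proof}
An eligible edge becomes ineligible when it enters or leaves $M$. So flipping paths creates no eligible edges, and no node on a flipped path is matched by an eligible edge afterwards.

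In particular, Step 1 just removes the nodes of its paths from $\Gamma$. By maximality no augmenting path remains, and Lemma~\ref{lem:search}(a) applies in Step 2. After that step no eligible edge joins two outer nodes, and every new blossom lies within an outer node.

By induction, every node of $\Out$ is an outer node, reached from a root by a directed path that avoids the paths of Step 3. By maximality it is not a target, and it has no eligible edge to a terminal that Step 3 left unused. A terminal that was used is now matched by a heavy edge, so it is no longer a terminal.

Finally, $\In$ contains no outer node. This excludes roots, new blossoms, and the new terminals that Step 3 creates by freeing outer nodes.
\end{proof}

\begin{claim}\label{cl:inv}
A phase preserves Property~\ref{prop:inv}.
\end{claim}
\begin{proof}
An edge that becomes matched or becomes a blossom edge was eligible or was already a blossom edge. So Steps 1--3 preserve (a)--(c).

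In Step 4 the duals stay nonnegative by Claim~\ref{cl:sets} and positivity, and $yz$ does not change inside nodes. Eligible edges and blossom edges have even $yz$. Hence all vertices in the nodes of $\Out\cup\In$ have $y$ of the same parity as the active vertices. We now check the edges between nodes.

For domination, consider an edge with one end in $\Out$ and the other not in $\In$. It is unmatched, since the mate of a node of $\Out$ is in $\In$. If it is light, its end in $\Out$ still has $y\ge\theta\ge\hat w(e)$ after the step. If it is heavy, it is ineligible, so $yz(e)\ge\hat w(e)-1$. When both ends are in $\Out$, parity gives $yz(e)\ge\hat w(e)$. In each case domination survives.

For tightness, consider a matched edge with one end in $\In$ and the other not in $\Out$. It is heavy because $\In$ contains no terminal, and it is ineligible. So $yz(e)\le\hat w(e)-1$. When both ends are in $\In$, parity gives $yz(e)\le\hat w(e)-2$.
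\end{proof}

A \emph{round} consists of $T$ consecutive phases with the same $\theta$, in which $A$ is passed on from each phase to the next. At its start, all active vertices must have $y>\theta$.

\begin{lemma}\label{lem:round}
A round that starts with $f$ active vertices decreases $\Phi$ by at least $Tf-8U\nu/\bar\theta$. It does not increase $n_0$.
\end{lemma}
\begin{proof}
Suppose $g$ vertices leave $A$ during the round. Each of them is replaced by at most one free vertex. That vertex is low: it is a low base, or an end of a light edge that was matched. No other vertices become free, and $y$ never increases on a free vertex. Hence $F$ drops by at least $g$, and $n_0$ does not grow.

Next we bound the change in $\val$. Let $(y_0,z_0)$ be the dual at the start, and let $M$ be the matching at the end. Apply \eqref{eq:weak} to $M$ for both duals; for the final dual it is an equality. We get
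\[\val-\val_0\le\sum_{e\in M}\big(yz(e)-y_0z_0(e)\big)+\sum_{v\text{ free}}\big(y(v)-y_0(v)\big).\]
A heavy edge contributes at most $2$ to the first sum. It has $\hat w\ge\bar\theta$, so $M$ has at most $2U\nu/\bar\theta$ heavy edges.

A light edge of $M$ contributes $0$. Indeed, it is never eligible, so at each moment of the round it was a blossom edge or a matched edge between two terminals. In neither case does Step 4 change its value.

In the second sum, the $f-g$ vertices that are still active contribute $-T$ each. At most $g$ vertices were freed during the round, and they contribute at most $T$ each. The other terms are at most $0$. Altogether,
\[\Delta\val+2T\Delta F\le\frac{4U\nu}{\bar\theta}-T(f-g)+Tg-2Tg=\frac{4U\nu}{\bar\theta}-Tf.\]

It remains to bound the change in $\Pi$. Consider a large blossom all of whose vertices have $y\ge\theta$. By tightness, it contains at least $\tau/2$ matched edges with $\hat w\ge\bar\theta$. So at most $s=4U\nu/(\bar\theta\tau)$ such blossoms can be pairwise disjoint. In particular, $\Out$ contains at most $s$ large blossoms in each phase, and $\frac12\sum_{B\text{ large}}z(B)$ grows by at most $Ts$.

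A new blossom survives its first phase only if it lies within a node of $\Out$. Its vertices then keep $y\ge\theta$ for the rest of the round. So $\lambda$ grows by at most $s$. Therefore $\Delta\Pi\le5TLs=4U\nu/\bar\theta$.
\end{proof}

\subsection{Handling Deletions}

To \emph{liquidate} a blossom $B$ is to add $z(B)/2$ to $y$ on all its vertices and remove $B$ from $\Omega$. This leaves $yz$ unchanged inside $B$, does not decrease it elsewhere, and increases $\val$ by $z(B)/2$.

We only liquidate blossoms in the following way. Take a maximal blossom $B$ and a vertex $v\in B$. Unmatch the edge leaving $B$, if there is one, and rotate $B$ to have base $v$. Then liquidate all blossoms that contain $v$, or all large ones that do. No matched edge and no remaining blossom edge leaves a liquidated blossom. Hence Property~\ref{prop:inv} is preserved.

\paragraph{Description of \textsc{Open}.}
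While some maximal blossom $B$ is large, choose $v$ in a minimal large blossom inside $B$, and liquidate the large blossoms containing $v$ as above.

\begin{claim}\label{cl:open}
\textsc{Open} removes all large blossoms and does not increase $\Phi$. It increases $n_0$ by at most $4\nu/\tau$, and $\val$ by at most $\eps\cdot\val$. It takes time linear in the size of the blossom forest.
\end{claim}
\begin{proof}
Each iteration decreases $\lambda$ by one and creates at most two free vertices. So it increases $2TF$ by at most $4TL$. This increase, and that of $\val$, are paid for by the decrease of $\Pi$. The bounds on $n_0$ and $\val$ follow from \eqref{eq:large}.

For the running time, process the forest from the top down, and postpone the rematching inside a child until that child is reached. Accumulate the increments of $y$ on the way down. Each blossom is then handled once.
\end{proof}

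\begin{lemma}\label{lem:repair}
Suppose there are no large blossoms. A procedure \textsc{Repair} deletes any given edge and restores Property~\ref{prop:inv} with $O(\tau^2)$ operations and edge lookups. It increases $\Phi$ by at most $4TL$ and $n_0$ by at most $2$. The value $yz$ decreases only on edges inside one set of at most $\tau$ vertices.
\end{lemma}
\begin{proof}
If the edge $e$ is not a blossom edge, we just remove it, from $M$ as well if necessary.

Otherwise let $B$ be the maximal blossom containing $e$, and let $v$ be an end of $e$. Let $\phi$ be the restriction of $y$ to $B$, and let $z_0$ be the restriction of $z$ to the blossoms within $B$. Liquidate all blossoms containing $v$ as above. Now $v$ is the only free vertex of $B$. The edge $e$ is neither matched nor a blossom edge, and we remove it.

For an edge $e'$ of $H[B]$, put $\omega(e')=yz(e')$ if it is matched or is a blossom edge, and $\omega(e')=\hat w(e')-2$ otherwise. The matched edges inside $B$ were blossom edges. So in all cases $\omega(e')$ is even and lies in $\{\hat w(e')-2,\hat w(e')\}$.

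Give the edge $ab$ the local weight $\omega(ab)-\phi(a)-\phi(b)$. The dual $(y-\phi,z)$ satisfies the hypotheses of Lemma~\ref{lem:search}(b) for these weights. Run the search, and add $\phi$ back to the result.

The tight edges of the search have even $yz$, so the vertices of the search tree have $y$ of equal parity. Hence all dual steps are integers, and granularity is preserved. Domination and tightness hold inside $B$ by the choice of $\omega$. Edges leaving $B$ are unmatched, and they remain dominated because $y\ge\phi$.

Liquidation did not change $yz$ on the matched edges and blossom edges inside $B$. So the dual $(0,z_0)$ also covers all local weights. The search returns an optimal local dual, and therefore $\val$ ends up no larger than it was before the deletion. In both cases at most two free vertices are created, and no large blossom is.
\end{proof}

\section{Algorithm \SM}\label{sec:sparse}

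\paragraph{Description of \SM.}
Compute the weights $\hat w$. Set $y=W$ on the at most $2\nu$ ends of a maximal matching of $H$, and $y=0$ elsewhere. Start with $M=\Omega=\emptyset$. Property~\ref{prop:inv} holds. Now repeat the following.
\begin{enumerate}
\item If $\val\le(1-9\eps)U\nu$, run \textsc{Open}, return $(y/U,z/U)$, and terminate.
\item Otherwise, if $\Sigma>\eps U\nu$, choose the level $\theta$ that maximizes $\bar\theta n_\theta$. Split the free vertices with $y>\theta$ by the parity of $y$, and run a round with the larger class as $A$.
\item Otherwise, output $M$ and wait for a deletion. Run \textsc{Open} if a large blossom exists, and then \textsc{Repair}.
\end{enumerate}

In Step 3, \eqref{eq:gap} gives $\hat w(M)>(1-10\eps)U\nu$. So $w(M)\ge(1-11\eps)\nu$ by \eqref{eq:scale}. Lemma~\ref{lem:sparse}(a) follows from domination, \eqref{eq:scale} and Claim~\ref{cl:open}. Parts (b) and (c) follow from the bound $yz\le2W\le8RU$ and the next claim.

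\begin{claim}\label{cl:code}
At the start of each phase and at termination, at most $6\nu$ vertices have $y>0$, and there are at most $3\nu$ blossom edges. The function $yz$ is determined by at most $9\nu$ edges of the initial $H$, each labelled with three integers in $[0,W]$.
\end{claim}
\begin{proof}
Initially $n_0\le2\nu$, and whenever Step 3 starts, $n_0\le\Sigma/U\le\eps\nu$. By Lemma~\ref{lem:round}, Claim~\ref{cl:open} and Lemma~\ref{lem:repair}, we always have $n_0\le4\nu$. At most $2\nu$ vertices are matched. A blossom $B$ has at most $3(|B|-1)/2$ blossom edges, which is three times its number of matched edges.

Take all blossom edges, and one incident edge for each vertex with $y>0$. Label each with the values $y$ of its ends. Add the label $z(e)$ if it is a blossom edge, and $0$ otherwise. This determines $y$.

We claim that $z(uv)$ is the largest $t$ such that $u$ and $v$ are connected by edges whose third label is at least $t$, or $0$ if they are not connected. If no blossom contains both, then no path of blossom edges joins them. Otherwise let $B$ be the smallest blossom containing both. Its blossom edges connect $u$ and $v$ and have labels at least $z(uv)$. Conversely, every path from $u$ to $v$ leaves the child of $B$ that contains $u$, and it does so by an edge with label at most $z(uv)$.
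\end{proof}

\subsection{Runtime}

\begin{lemma}\label{lem:phases}
During $D$ deletions, the number of phases is $N_{\rm ph}=\Ot\big(W+RD/(\eps^2\nu)\big)$.
\end{lemma}
\begin{proof}
Whenever Step 2 or Step 3 starts, $\Phi\ge\eps U\nu$. Consider the start of a round, when $\Sigma>\eps U\nu$. We have $\val\le(1+\eps)U\nu+\Sigma$ by \eqref{eq:gap}. Also $TF\le\Sigma$ since $T\le U$, and $\Pi\le\eps\cdot\val+\eps U\nu$ by \eqref{eq:large}. Hence $\Phi=O(\Sigma)$.

The round has $f\ge\Sigma/(2L\bar\theta)$ active vertices. By the choice of $T$, it follows that $8U\nu/\bar\theta\le Tf/2$. By Lemma~\ref{lem:round}, the round decreases $\Phi$ by at least $T\Sigma/(4LW)$. This is an $\Omega(T/(LW))$ fraction of $\Phi$.

Initially $\Phi=O(W\nu)=O(RU\nu)$. A deletion increases $\Phi$ by at most $4TL$, and so it increases $\ln\Phi$ by at most $4TL/(\eps U\nu)$. The number of rounds is therefore at most
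\[1+O\Big(\frac{LW}T\Big)\Big(\log\frac R\eps+\frac{DTL}{\eps U\nu}\Big).\]
Multiply by $T$ and use $W\le4RU$.
\end{proof}

The \emph{slack} of an edge is $\sigma(e)=yz(e)-\hat w(e)+2$. An eligible unmatched edge has slack $0$. By Lemma~\ref{lem:search}(a) and Claim~\ref{cl:code}, a phase takes time $O(\min\{\nu,h\})$ plus the time needed to list the edges of slack $0$. The next lemma is the only place where the perturbation is used. Let $\Lambda=dR/\eps$.

\begin{lemma}\label{lem:tight}
With probability at least $1-\Lambda^{-3}$, the following holds for every function $yz$ that has a description as in Claim~\ref{cl:code} and every integer $s\ge1$. Only $O(\nu(s+\log\Lambda))$ edges of the initial $H$ have slack in $[0,s]$.
\end{lemma}
\begin{proof}
Since $h\le d\nu$ and $W=\poly(\Lambda)$, there are $\Lambda^{O(\nu)}$ descriptions. This family does not depend on the $\xi_e$. Fix one description and one $s$.

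Each $\xi_e$ is uniform on more than $\eps U/4\ge8d$ values, and at most $s/2+1$ of them put the slack of $e$ in $[0,s]$. So the number of such edges is a sum of independent indicators with mean at most $s\nu$. By the Chernoff bound, it exceeds any $t\ge6s\nu$ with probability at most $2^{-t}$. Take $t=6s\nu+C\nu\log_2\Lambda$ for a large constant $C$, and sum over all descriptions and all $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Only the time bounds remain. \textsc{Open} runs at most once per round and once at termination, so its cost is dominated by that of the phases. The quantities $\val$ and $\Sigma$ are updated along with the duals.

The deterministic version scans all edges in every phase, and does its edge lookups by binary search. Here $W=\Ot(R/\eps)$, so by Lemma~\ref{lem:phases} it takes time
\[\Ot\big(N_{\rm ph}h+D\tau^2\log n\big)=\Ot\big(Rh\eps^{-1}+RD\eps^{-2}(d+\log n)\big).\]

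The randomized version inspects edges lazily, at the starts of phases. All edges are inspected in the first phase. An edge found to have slack $\sigma$ is scheduled for $\max\{1,\lfloor\sigma/2\rfloor\}$ phases later. \textsc{Repair} reschedules the at most $\tau^2$ edges whose slack it may decrease for the next phase. Otherwise a slack decreases only in phases, by at most $2$ each time. So every edge of slack $0$ is inspected in the phase that needs it.

Suppose the event of Lemma~\ref{lem:tight} holds. For a power of two $s$, say that an inspection has \emph{scale} $s$ if $s\le\sigma+1<2s$. There are $O(\log\Lambda)$ scales. Fix one, and cut the phases into windows of length $s$.

In a window, an edge has $O(1)$ inspections of scale $s$, plus $O(1)$ for each time it is rescheduled. If it has such an inspection and is not rescheduled in the window, then its slack at the start of the window was at most $4s$. So the number of inspections of scale $s$ is
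\[O\Big(D\tau^2+\lceil N_{\rm ph}/s\rceil\cdot\min\{h,\ \nu(s+\log\Lambda)\}\Big)=O\big(D\tau^2+h+N_{\rm ph}\min\{\nu,h\}\log\Lambda\big).\]
We have $W=\Ot(Rd/\eps)$ and $d\cdot\min\{\nu,h\}\le2h$. By Lemma~\ref{lem:phases}, the total time is therefore $(Rh\eps^{-1}+RD\eps^{-2})\plog\,\Lambda$, for every sequence of deletions.

If the event fails, there are still at most $N_{\rm ph}h$ inspections. Since $D\le h\le d\nu$, this is $\Ot(\Lambda^2h)$. So failures add only $\Ot(h)$ to the expected time.
\end{proof}

\end{document}
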